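\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Anomalous Scaling Limits for Fully Nonlinear Diffusion Equations with Random Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u(t,x)$, $t>0$, $x\in\R^n$, $n\ge2$, solve $\partial_tu=\Delta u+\gamma F(D^2u)$, where $F$ is positively homogeneous of degree one and smooth off the origin, $\gamma$ is small and fixed, and $u(0,\cdot)$ belongs to a class of short-range subordinated Gaussian fields. We prove that $u$ has a large-scale limit which, up to two constants, does not depend on the initial field. The limit is a self-similar random solution of the same equation. For convex nonlinear $F$ it is non-Gaussian, it is independent of the large-scale limit of the noise that generates the data, and its exponent is anomalous: the central limit exponent $n/4$ is replaced by $n/4-c\gamma^2+o(\gamma^2)$ with $c>0$.
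\end{abstract}

{\it Short title:} Anomalous Scaling Limits

{\it AMS classification numbers:} 60G60; 60G18; 35K55; 35R60.

{\it Key words:} Large-scale limits; Random initial data; Subordinated Gaussian fields; Fully nonlinear diffusion; Anomalous exponents; Renormalization group.

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{eq}
\partial_tu=\Delta u+\gamma F(D^2u),\qquad u(0,x)=u_0(x),\qquad t\ge0,\ x\in\R^n,
\end{equation}
where $u_0$ is a homogeneous random field and $F$ is positively homogeneous of degree one. The main example is the Hilbert--Schmidt norm $F(M)=|M|$. For $\gamma>0$ it gives the Bellman equation $\partial_tu=\sup_{|M-I|\le\gamma}M:D^2u$. We ask for the large-scale limit of the solution field.

Questions of this kind were raised by Kamp\'e de F\'eriet \cite{KF} and Rosenblatt \cite{R}, with the decay of homogeneous turbulence in mind. For linear equations with subordinated Gaussian data there are two standard answers; see Anh and Leonenko \cite{AL} for the heat equation and Liu and Shieh \cite{LS} for relativistic diffusion. Short-range data decay like $t^{-n/4}$ and have a Gaussian limit, as in Breuer and Major \cite{BM}. Long-range data lead to multiple Wiener integrals, as in \cite{DM,T}. In both cases the exponent can be read off from the initial spectrum. For Burgers' equation, where explicit formulas are available, see \cite{W}.

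Recent work treats nonlinear equations without explicit formulas. For the weakly coupled planar Allen--Cahn equation the limit is Gaussian \cite{GRZ,CD}. The closest result to ours is that of Piernot and Ying \cite{PY} on the Allen--Cahn equation in dimension $n\ge3$. There the nonlinearity creates new noise during an initial time layer. This changes the limiting variance, but the limit is again Gaussian with exponent $n/4$.

A third kind of behavior, in which the exponent is selected by the nonlinear dynamics, was proposed for decaying turbulence by Barenblatt and Gavrilov \cite{BG}. For \emph{deterministic, localized} data, such self-similarity of the second kind is well understood for equations like \eqref{eq}; see \cite{Ba,GMOL,KPV,AT}. Those results concern solutions of one sign that decay at infinity, and do not apply to homogeneous random data.

We prove that \eqref{eq} with short-range random data has this third kind of behavior. Theorem 1 gives a universal exponent $\nu$ and a universal non-Gaussian self-similar limit. Theorem 2 shows that $\nu<n/4$ for convex nonlinear $F$. Theorem 3 shows that the limit is then independent of the large-scale limit of the initial noise. The reason is that noise is created at every time scale, in proportion to the noise already present. To our knowledge, this is the first limit theorem with an anomalous exponent for a nonlinear parabolic equation with short-range random data.

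We follow the solution through the scales $L^j$, as in the renormalization group method of Bricmont, Kupiainen and Lin \cite{BKL}, but we must compare laws instead of solutions. We differentiate an expectation along a path of solutions and show that the derivative is exponentially small in the number of scales, once the mean and the amplitude are fixed. The key step is a resampling identity in the spirit of Stein's method \cite{Ch}. Since $F''$ is singular at the origin, we also need a small-ball estimate for $D^2u$ that is uniform over the scales. It comes from a variant of Erd\H{o}s' argument for the Littlewood--Offord problem \cite{Er}.

Section 2 contains the assumptions and notation, Section 3 the results, and Section 4 the proofs. An analytic lemma is proved in the Appendix.

\section{Preliminaries}

\subsection{Green operators}

Throughout, $n\ge2$, $g_t$ is the Green function of $\partial_t-\Delta$, and $B_r(x)$ is a ball, with $B_r=B_r(0)$. We fix the exponents
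\[
p=20/9,\qquad P=200(n+2).
\]

\textbf{Condition A.} The function $F$, defined on symmetric $n\times n$ matrices, is $C^3$ off the origin, and $F(sM)=sF(M)$ for $s\ge0$.

\medskip
Thus $|F^{(k)}(M)|\le C|M|^{1-k}$ for $k\le3$, and
\begin{equation}\label{taylor}
\begin{split}
|F'(M+M')-F'(M)|&\le C\min(1,|M'|/|M|),\\
|F'(M+M')-F'(M)-F''(M)M'|&\le C(|M'|/|M|)^{11/10}.
\end{split}
\end{equation}
We put $F'(0)=0$. For a measurable matrix field $a$ with $|a|\le\sup|F'|$, let $\G_af$ be the solution with zero initial value of
\begin{equation}\label{lin}
\partial_tw=\Delta w+\gamma\,a:D^2w+f.
\end{equation}
The difference of two solutions of \eqref{eq} solves \eqref{lin} with $f=0$, where $a$ is the mean of $F'$ along the segment joining their Hessians. By Euler's identity, so does each solution $u$ itself, with $a=F'(D^2u)$.

Let $Z_r=(1-r^2,1]\times B_r$. Let $y_1=0$, $y_2=(1,0,\dots,0)$, $y_3=(1,1,0,\dots,0)$ and $\Gamma_k(t,x)=D^2g_t(x-y_k)$. The next lemma is proved in the Appendix.

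\begin{Lemma}\label{L1}
Let $T\ge1$, and let $|\gamma|$ be small, depending on $n,F,T$.

\textup{(i)} Let $2\le q\le P$, and let $\varpi(x)>0$ satisfy $|\nabla\log\varpi|\le4$. If $\varpi f\in L^q((0,T)\times\R^n)$, there is a unique solution $w=\G_af$ for which the left side below is finite, and
\[
\big\|\varpi\,(|w|+|\nabla w|+|D^2w|+|\partial_tw|)\big\|_{L^q}\le C_T\|\varpi f\|_{L^q}.
\]

\textup{(ii)} If $u$ solves \eqref{eq} in $Z_1$, then the norms on $Z_{1/2}$ of $\nabla u$ in $W^{2,1}_P$ and of $D^2u$ in the parabolic H\"older space $C^{1/2}$ are at most $C\|\nabla u\|_{L^P(Z_1)}$.

\textup{(iii)} There are $\eps_0,c>0$ with the following property. If $w$ solves \eqref{lin} with $f=0$ in $Z_{1/2}$, and $\|D^2w-\sum_k\xi_k\Gamma_k\|_{L^2(Z_{1/2})}\le\eps_0|\xi|$ for some $\xi\in\R^3$, then $\|D^2w\|_{L^\infty(Z_r)}\ge c\,r^{1/1000}|\xi|$ for all $r\le1/2$.
\end{Lemma}

By (i), the contraction principle and parabolic scaling, for small $\gamma$ the problem \eqref{eq} has a unique global solution in these weighted spaces whenever $u_0$ and its first two derivatives grow polynomially. Both \eqref{eq} and \eqref{lin} obey the comparison principle \cite[Chapter VII]{Li}.

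\subsection{Subordinated Gaussian fields as initial data}

\textbf{Condition B.} We have $u_0(x)=h(\zeta_1(x),\dots,\zeta_d(x))$. Here $\zeta_i=k_i*W_i$, the $W_i$ are independent white noises on $\R^n$, and $k_i\in C_c^\infty(\R^n)$ with $k_1\ge0$. The function $h$ is $C^2$, and for some constant $K$,
\[
K^{-1}\le\partial_1h\le K,\qquad |h(z)|+|\nabla h(z)|+|D^2h(z)|\le K(1+|z|)^K.
\]
The constant $K$ also bounds $d$, $1/\!\int k_1$ and the $C^2$ norms of the $k_i$, and the $k_i$ are supported in $B_K$.

\medskip
Examples are $\zeta_1$ itself, and $\zeta_1$ plus any polynomial in $\zeta_2,\dots,\zeta_d$.

All random elements below are functions of finitely many independent white noises, which we call the noise. If $Y$ is such an element of a Banach space, $Y(x)$ denotes its value at the noise translated by $x$. Thus a homogeneous field is identified with its value at the origin, or with its restriction to $B_1$. Following Wu \cite{Wu}, we measure dependence by resampling. Let $Y^{[r]}$ be obtained by resampling the noise outside $B_r$. For a \emph{rate} $b>0$ put
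\begin{align*}
\|Y\|_{q,b}&=\|Y\|_q+\sup_{r\ge0}e^{br}\|Y-Y^{[r]}\|_q,\\
\dn{Y}_{q,b}&=\|Y\|_{1,b}+\inf\{\|\mu\|_{q,b}:\ \mu\ge|Y|\},
\end{align*}
where $\|\cdot\|_q$ is the norm in $L^q(\PP)$. We call $\mu$ a \emph{majorant}, and write $\dn{Y}_q$ when $b=1$.

We use four elementary facts. First, $Y$ is within $e^{-br}\|Y\|_{q,b}$, in $L^q$, of its conditional expectation given the noise in $B_r$. So two white noises that agree on $B_r$ give values within $2e^{-br}\|Y\|_{q,b}$ of each other. Second, by H\"older's inequality, for $q'>q$ and all small $\vartheta>0$,
\begin{equation}\label{interp}
\|Y\|_{q,\vartheta b}\le C\|Y\|_{q'}^{1-\vartheta}\|Y\|_{1,b}^{\vartheta}.
\end{equation}
Third, for real fields, $|\Cov(X(0),Y(x))|\le C\|X\|_{2,b}\|Y\|_{2,b}e^{-b|x|/2}$. We can therefore define
\[
\langle X,Y\rangle=\int\Cov(X(0),Y(x))\,dx,\qquad s(X)=\langle X,X\rangle^{1/2}.
\]
This form is nonnegative, and is unchanged when either field is convolved with $g_t$. Fourth, for $q\ge2$ and deterministic $\phi$,
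\begin{equation}\label{ros}
\Big\|\int\phi\,(X-\E X)\Big\|_q\le C\sum_{k\ge0}(1+k)^n\Big(\|\phi\|_{L^2}\|X-X^{[k]}\|_2+\|\phi\|_{L^q}\|X-X^{[k]}\|_q\Big).
\end{equation}
To see this, write $X-\E X$ as the sum of the increments of its conditional expectations given the noise in $B_1,B_2,\dots$. For the $k$-th increment, cut $\R^n$ into cubes of side $2k$. They fall into $2^n$ classes within which the integrals are independent, and Rosenthal's inequality applies.

\section{Main results}

The symbol $\Rightarrow$ denotes convergence in law, for locally uniform convergence on $(0,\infty)\times\R^n$.

\subsection{The large-scale limit}

\begin{Theorem}\label{T1}
Let $F$ satisfy Condition A. For every $K$ there are $\gamma_0,\kappa>0$ such that, for $|\gamma|\le\gamma_0$, there are an exponent $\nu>0$ and a random field $U$ with the following properties.

\textup{(i)} For every $u_0$ satisfying Condition B with constant $K$, there are constants $\bar u\in\R$ and $A>0$ such that, as $T\to\infty$,
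\[
T^{\nu}\big\{u(Tt,\sqrt Tx)-\bar u\big\}\Rightarrow A\,U(t,x),\qquad \Var u(T,0)=A^2T^{-2\nu}\big(1+O(T^{-\kappa})\big).
\]
The exponent $\nu$ and the law of $U$ depend only on $n$ and $\gamma F$.

\textup{(ii)} The field $U$ is a classical solution of $\partial_tU=\Delta U+\gamma F(D^2U)$ on $(0,\infty)\times\R^n$. It is homogeneous in $x$, $\Var U(1,0)=1$, and the covariance of $U(1,\cdot)$ decays exponentially. For every $b>0$, the field $b^\nu U(bt,\sqrt bx)$ has the law of $U$.

\textup{(iii)} Unless $\gamma F$ is linear, the space-time field $U$ is not Gaussian.
\end{Theorem}

\subsection{The anomalous exponent}

Let $V(t)=g_t*W$, with $W$ a white noise. Up to constants, this is the Gaussian large-scale limit found in \cite[Theorem 1]{LS}.

\begin{Theorem}\label{T2}
As $\gamma\to0$,
\[
\nu=\frac n4-\frac{c_F}2\gamma^2+o(\gamma^2),\qquad c_F=\int_0^\infty\big\langle F(D^2V(1)),F(D^2V(t))\big\rangle\,dt.
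\]
If $F$ is convex and not linear, then $c_F>0$. In that case $\nu<n/4$ for all small $\gamma\ne0$.
\end{Theorem}

\begin{Theorem}\label{T3}
Suppose that $\nu<n/4$. Then the convergence in Theorem \ref{T1} holds jointly with that of the rescaled noises $\phi\mapsto T^{-n/4}\int\phi(x/\sqrt T)\,W_i(dx)$, and $U$ is independent of the limiting white noises.
\end{Theorem}

\textbf{Remark.} Equation \eqref{eq} is invariant under $u\mapsto b^\nu u(bt,\sqrt bx)$ for every $\nu$, so scaling does not determine the exponent. The quantity $s(u(t))^2$ plays the role of the Loitsyansky or Saffman integral. The heat equation conserves it, while here it grows like $t^{n/2-2\nu}$.

\textbf{Remark.} The coupling $\gamma$ is fixed as $T\to\infty$, but its smallness depends on $K$. We do not treat $n=1$, or nonlinearities that are singular off the origin, such as $|\Delta u|$. The monotonicity of $h$ in one variable is needed for Lemma \ref{L3}.

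\section{Proofs of Theorems}

Constants $C,c$ depend only on $n,F,K$. Constants $C_L$ may also depend on a large number $L$. We first choose $L$, and then take $\gamma$ so small that the products $C_L|\gamma|^{1/2}$ which occur are as small as we wish.

Let $u^1,u^2$ be solutions whose data satisfy Condition B and are built from independent noises. For $\theta\in[0,\pi/2]$ define $u=u^\theta$ by
\begin{equation}\label{path}
u=u^1\cos\theta+u^2\sin\theta\quad(t\le4L^2),\qquad \partial_tu=\Delta u+\gamma F(D^2u)\quad(t>4L^2).
\end{equation}
This is a path from $u^1$ to $u^2$. All estimates are uniform in $\theta$.

At \emph{level} $j$ we use the rescaled noise and the fields
\[
u_j(t,x)=\sigma_j^{-1}u(L^{2j}t,L^jx),\qquad H_j=D^2u_j.
\]
We often use that \emph{a rate $c$ at level $j$ is a rate $cL\ge1$ at level $j+1$}.

Fix a smooth nondecreasing $\chi(t)$, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$, and put $\chi_+(t)=\chi(t/L^2)$. A \emph{source} is a function on $[1,2]\times\R^n$. If $w$ solves \eqref{lin} with $f=0$ for $t\ge1$, then $\chi w=\G_a(\chi'w)$. For a source $f$ let $\tilde f=\int g_{3-t}*f(t)\,dt$. We put
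\[
f_j=\chi'(u_j-\E u_j),
\]
and choose $\sigma_j>0$ so that $s(\tilde f_j)=1$. Let $\lambda_j=L^{n/2}\sigma_{j+1}/\sigma_j$. The passage from level $j$ to level $j+1$ is described by
\[
\RR_af(t,x)=\lambda_j^{-1}L^{n/2}\chi'(t)(\G_af)(L^2t,Lx),\qquad \A X(t,x)=L^{n/2}\chi'(t)(g_{L^2t-3}*X)(Lx).
\]
Since $\G_af=\G_0f+\gamma\G_0(a:D^2\G_af)$, the source $\lambda_j\RR_af$ is $\A\tilde f$ plus a term with a factor $\gamma$.

For a homogeneous space-time field, the norms $\|\cdot\|_{q,b}$ and $\dn{\cdot}_{q,b}$ refer to its restriction to $[1,8L^2]\times B_1$, regarded as an element of $L^q$.

\subsection*{Step 1. Bounds at all scales}

\begin{Lemma}\label{L2}
For all $j$, $\|f_j\|_{P,1}\le C$ and $|\lambda_j-1|\le C_L|\gamma|$. For $j\ge1$, the fields $u_j-\E u_j$ and $H_j$ have $\|\cdot\|_{P,c}\le C_L$, and the $C^{1/2}$ norm of $H_j$ on $[1,8L^2]\times B_1$ has $P$-th moment at most $C_L$. For $j\ge1$ and $1\le t\le8L^2$, we have $C_L^{-1}\le\Var u_j(t,0)\le C_L$ and $|s(u_j(t))-1|\le C_L|\gamma|$.
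\end{Lemma}

\begin{proof}
First take $u=u^1$. Projection on the first chaos gives $s(u_0)\ge K^{-1}\int k_1$. By Lemma \ref{L1}, $u$ differs from the heat solution by $O(\gamma)$ in $\|\cdot\|_{P,1}$ for $t\le2$. Hence $c\le\sigma_0\le C$ and $\|f_0\|_{P,1}\le C$.

Let $X$ be a real field at level $j$. For $|x|\le1$ we have $\A X(t,x)=\int\phi X$, where $|\phi(y)|\le\bar\phi(y)=CL^{-n/2}e^{-c|y|^2/L^2}$. Put $\phi_r=\phi1_{|y|\ge Lr/2}$, so that $\|\phi_r\|_{L^q}\le CL^{n/q-n/2}e^{-r}$. For $r\ge1$,
\begin{equation}\label{far}
\Big\|\int\phi\,(X-X^{[Lr]})\Big\|_q\le2\Big\|\int\phi_r(X-\E X)\Big\|_q+CL^{n/2}e^{-bLr/2}\|X\|_{q,b}.
\end{equation}
Moreover,
\begin{equation}\label{var}
\Var\int\phi_rX=s(X)^2\|\phi_r\|_{L^2}^2-\frac12\int\Cov(X(0),X(z))\,\|\phi_r-\phi_r(\cdot+z)\|_{L^2}^2\,dz,
\end{equation}
and the last squared norm is at most $Ce^{-2r}|z|/L$.

Let $K_q=\|f_j\|_{q,1}$ and $K_q'=\|f_{j+1}\|_{q,1}$. Then $\|\tilde f_j\|_{q,1/2}\le CK_q$. For suitable coefficients $a,\bar a$, we have $\chi H_j=D^2\G_af_j$ and $\chi(H_j-H_j^{[r]})=D^2\G_{\bar a}(f_j-f_j^{[r]})$. Lemma \ref{L1}(i) with weight $e^{-|x|}$ gives $\|\chi H_j\|_{P,c}\le C_LK_P$, and likewise for lower derivatives of $u_j-\E u_j$. Hence $\|\lambda_jf_{j+1}-\A\tilde f_j\|_{P,1}\le C_L|\gamma|K_P$. The linear step $f\mapsto\A\tilde f$ preserves $s(\tilde f)$, so $|\lambda_j-1|\le C_L|\gamma|K_P$. Now \eqref{far}, \eqref{var} and \eqref{ros} give
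\[
K_2'\le C+CL^{-c}K_2+C_L|\gamma|K_P,\qquad K_P'\le CK_2+(CL^{-c}+C_L|\gamma|)K_P.
\]
By induction, $K_2$ and $K_P$ are bounded independently of $j$ and $L$.

The H\"older bound follows from Lemma \ref{L1}(ii); times near $[1,2]$ are covered by level $j-1$. Up to $O(C_L\gamma)$, the field $u_j(t)-\E u_j(t)$ is the rescaled heat evolution of $\tilde f_{j-1}$ over a time at least $L^2-3$. With \eqref{var}, this gives the last assertion.

For general $\theta$, the sources $f_0,f_1$ are combinations of those of $u^1,u^2$, with coefficients whose squares sum to one. Put $\hat u=u^1\cos\theta+u^2\sin\theta$. For $t>4L^2$, the difference $u-\hat u$ solves \eqref{lin} with
\[
f=\gamma\{F(D^2\hat u)-F(D^2u^1)\cos\theta-F(D^2u^2)\sin\theta\}.
\]
Lemma \ref{L1}(i) applies to it, to its changes under resampling, and to its difference quotients in $x$. This gives the bounds at level 1, and the induction continues as before.
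\end{proof}

\subsection*{Step 2. A small-ball estimate}

Let $E$ be the space of sources with $|\alpha|_E=\|e^{|x|/2}\alpha\|_{L^P}<\infty$. The \emph{mass} $\int\alpha$ is the space-time integral. The source $\ee=\chi'(t)g_t(x)$ has mass one. The heat part of $L^{n/2}\RR_a\alpha$ is $\lambda_j^{-1}\chi'(t)\iint g_{t-\tau/L^2}(x-y/L)\alpha(\tau,y)\,dy\,d\tau$. By Lemma \ref{L1}(i) we therefore have, for every coefficient $a$,
\begin{equation}\label{mass}
\Big|L^{n/2}\RR_a\alpha-\Big(\int\alpha\Big)\ee\Big|_E\le CL^{-1}|\alpha|_E.
\end{equation}
Suppose that $|\alpha|_E\le\Lambda\int\alpha$, where $\Lambda\ge2|\ee|_E$ is independent of $L$. By \eqref{mass} this inequality is preserved by $\RR_a$. After $m\ge1$ steps, with arbitrary coefficients, $\alpha$ has become
\begin{equation}\label{cone}
\xi\,\big(\ee+O(\Lambda/L)\big),\qquad \xi\ge(2L^{n/2})^{-m}\int\alpha.
\end{equation}
The same holds for sources centered at other points.

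\begin{Lemma}\label{L3}
For $j\ge1$, $4\le t\le4L^2$ and $\eps>0$, we have $\PP(|H_j(t,0)|\le\eps)\le C_L\eps^{2.9}$.
\end{Lemma}

\begin{proof}
We may assume that $\eps$ is small, depending on $L$. Let $m$ be the largest integer with $(2L^{n/2})^{-m}\ge\eps^{0.99}$. For large $L$ we have $3^m\le\eps^{-0.01}$. Let $\eps_1$ be a small constant, depending on $\eps_0$.

\emph{Case 1: $i=j-m\ge2$.} We work at level $i$. For $k=1,2,3$, choose a group of $N\ge c(L^m/m^2)^n$ points in $B_{\eps_1L^m}(L^m\sqrt t\,y_k)$, with all mutual distances at least $m^2$. Take an independent copy of the noise. For $\omega\in\{0,1\}^{3N}$, use this copy in the unit cube around each point $z$ with $\omega_z=1$, and mark the resulting fields by $\omega$.

Consider the change of $f_i$ when only the cube around $z$ is switched. Its norm in $E$, centered at $z$, has $P$-th moment at most $C$ by Lemma \ref{L2}. Its mass has second moment at least $2s(\tilde f_i)^2=2$, by the Efron--Stein inequality for the integral of $\tilde f_i$ over a large box. Let $\beta_z$ be the conditional expectation of this change given both noises in $B_{m^2/3}(z)$. This alters it by $O(e^{-cm^2})$, and the $\beta_z$ are independent. Call $z$ \emph{good} if $|\int\beta_z|\ge1$ and $|\beta_z|_E\le\Lambda$. For a suitable $\Lambda$ independent of $L$, this has probability at least $c$, by the Paley--Zygmund inequality.

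Every $x$ is within $m^2/2$ of at most one of the points $z$. Hence
\[
f_i^\omega=f_i+\sum_z\omega_z\beta_z+\rho^\omega,
\]
where $\rho^\omega$ has $L^P$ norm $O(e^{-cm^2})$ on every unit cylinder. Put
\[
\Theta^\omega=\int e^{-|x|/(4L^m)}\|\rho^\omega\|_{L^P([1,2]\times B_1(x))}\,dx.
\]
Let $\mathcal E(\omega)$ be the event that $|H_j^\omega(t,0)|\le\eps$, that the H\"older norm of $H_j^\omega$ in Lemma \ref{L2} is at most $1/\eps$, and that $\Theta^\omega\le\eps^2$. For every fixed $\omega$,
\begin{equation}\label{event}
\PP(|H_j(t,0)|\le\eps)\le\PP(\mathcal E(\omega))+C_L\eps^3.
\end{equation}

Suppose that $\omega\ne\omega'$ differ only at good points, and that the nonzero numbers $(\omega'_z-\omega_z)\int\beta_z$ have one sign within each group. We claim that $\mathcal E(\omega)$ and $\mathcal E(\omega')$ cannot both occur. The difference $w=u_j^{\omega'}-u_j^\omega$ solves one linear equation \eqref{lin}, so we may propagate each $\beta_z$ separately by \eqref{cone}. Rescale parabolically so that $t$ becomes $1$. For small $\eps_1$ and large $L$, the good points contribute $\sum\xi_k\Gamma_k$ to $D^2w$, with an error at most $\eps_0|\xi|/2$ in $L^2(Z_{1/2})$, and $|\xi|\ge\eps^{0.99}/C_L$. The terms $\rho^\omega,\rho^{\omega'}$ contribute at most $C_L\eps^2$; to see this, cut them into pieces on unit balls and use \eqref{mass} and Lemma \ref{L1}(i). Lemma \ref{L1}(iii) with $r=\eps^4$ now gives $\sup_{Z_r}|D^2w|\ge\eps^{0.994}/C_L$. The two events give $\sup_{Z_r}|D^2w|\le C_L\eps$. This proves the claim.

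Take independent uniform variables $\tau_z\in[0,1]$, and define $\omega(v)$ for $v\in[0,1]^3$ as follows. At a good point of group $k$, let $\omega_z$ take the value that maximizes $\omega_z\int\beta_z$ if and only if $\tau_z\le\frac12+v_kN^{-1/2}$. At the other points let $\omega_z=1_{\tau_z\le1/2}$. Outside an event of probability $CNe^{-cm^2}$, every interval of values of $v_k$ of length $m^2N^{-1/2}$ contains a switch of some good point. By the claim, the set of $v$ for which $\mathcal E(\omega(v))$ occurs then has diameter at most $Cm^2N^{-1/2}\le C_L\eps^{0.98}$. Thus
\begin{equation}\label{avg}
\int_{[0,1]^3}\PP\big(\mathcal E(\omega(v))\big)\,dv\le C_L\eps^{2.94}.
\end{equation}
Given the noises, $\omega(0)$ is uniform, and the density of its law with respect to that of $\omega(v)$ has bounded moments of each fixed order. By H\"older's inequality, $\PP(\mathcal E(\omega(0)))\le C\,\PP(\mathcal E(\omega(v)))^{0.99}$. Now \eqref{avg} and \eqref{event} give the lemma.

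\emph{Case 2: $j<m+2$.} By symmetry assume $\cos\theta\ge1/2$. In the original units, shift the noise $W_1$ of $u^1$ by $v_kL^{-nj/2}$ on $B_{\eps_1L^j}(L^j\sqrt t\,y_k)$, $k=1,2,3$. The Cameron--Martin densities have bounded moments. The difference of the solutions for $v'$ and $v$ is
\[
\sum_k(v'_k-v_k)L^{-nj/2}\int_{B_{\eps_1L^j}(L^j\sqrt t\,y_k)}w_y\,dy.
\]
By Condition B, $w_y$ solves \eqref{lin} with $f=0$ and an initial value between $ck_1(\cdot-y)$ and $Ck_1(\cdot-y)$. By comparison and Lemma \ref{L1}(i), $\chi'w_y$ has mass at least $c$ and norm at most $C$ in $E$, centered at $y$. So \eqref{cone} and Lemma \ref{L1}(iii) apply, with $|\xi|\ge2^{-j}|v'-v|/C_L$. Define the events $\mathcal E$ as before, without $\Theta$. The set of $v$ for which they occur has diameter at most $C_L2^m\eps^{0.99}\le C_L\eps^{0.98}$, and we conclude as in Case 1.
\end{proof}

Since the time windows of consecutive levels adjoin, $\E|H_j(t,0)|^{-2.8}\le C_L$ for $j\ge2$ and $1\le t\le8L^2$. The same holds for $j=1$ and $t\ge4$.

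\subsection*{Step 3. Averaging and perturbation estimates}

For a real field $X$ and $R\ge1$, truncate $X$ to $[-R,R]$, take the conditional expectation given the noise in $B_R$, and subtract the mean. Call the result $X_R$. Below, $\delta(R)$ denotes quantities that tend to zero as $R\to\infty$, independently of $L$. We always take $L\ge R$.

\begin{Lemma}\label{L4}
Let $X$ be a real field at level $j$, and fix a rate $b$.

\textup{(i)} If $\dn{X}_{p,b}\le1$, then $s(X-X_R)\le\delta(R)$, and at level $j+1$,
\[
\dn{\A(X-\E X-X_R)}_p\le\delta(R)+C_RL^{-c}.
\]

\textup{(ii)} If $\dn{X}_{20,b}\le1$, then the average of $X-\E X$ over $B_{\sqrt L}$ has $\dn{\cdot}_{20}\le CL^{-c}$ at level $j+1$.
\end{Lemma}

\begin{proof}
(i) Let $X^\flat$ be the truncation of $X$ to $[-L^n,L^n]$, and let $Y=X^\flat-\E X^\flat-X_R$. Since $p>2$, \eqref{interp} gives $\|X\|_{2,c}\le C$. Hence $\|Y\|_{2,c}\le C$ and $\|Y\|_2\le\delta(R)$. Halving the rate, we get $\|Y\|_{2,c}\le\delta(R)$. The same holds for $X-\E X-X_R$, which proves the first assertion. Also $\|Y-Y^{[k]}\|_p\le C_R\min(1,L^ne^{-ck})$. By \eqref{ros} and \eqref{far},
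\[
\|\A Y\|_{p,1}\le\delta(R)+C_RL^{n/p-n/2}(\log L)^{n+1}.
\]

Let $\mu$ be a majorant of $X$ with $\|\mu\|_{p,b}\le2$. The rest $X-X^\flat$ has the majorant $\mu^\sharp=(\mu-L^n)_+$, which satisfies
\[
\|\mu^\sharp\|_{p,b}\le C,\qquad\|\mu^\sharp\|_{2,c}\le CL^{-c},\qquad\E\mu^\sharp\le CL^{n(1-p)}.
\]
After centering and applying $\A$, the rest has the majorant $C\int\bar\phi\,(\mu^\sharp+\E\mu^\sharp)$. This has $\|\cdot\|_{p,1}\le CL^{-c}$ by \eqref{ros} and \eqref{far}. The bound in $\|\cdot\|_{1,1}$ follows from \eqref{far} with $q=1$, where the term with $\phi_r$ is estimated through the majorant.

(ii) Repeat the proof without $X_R$, with $\phi$ the normalized indicator of $B_{\sqrt L}$. Now $\|\phi\|_{L^2}$ and $\|\phi\|_{L^{20}}$ are both $O(L^{-c})$.
\end{proof}

From now on, at level $j\ge2$, we write $a=F'(H_j)$, $\G=\G_a$ and $\RR=\RR_a$. For a field $\rho$ supported in $1\le t\le2L^2$, we add to the formula for $\RR\rho$ the term $\lambda_j^{-1}L^{n/2+2}\chi(t)\rho(L^2t,Lx)$. Then in every case $\RR\rho$ is the source at level $j+1$ that generates $\chi_+\G\rho$.

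We also use random elements $Q$ of the projective tensor product $E\hat\otimes E$. We write $Q_x$ for $Q(x)$ translated in space to the point $x$. The mass of $\alpha\otimes\beta$ is $\int\alpha\int\beta$. Put
\[
\rho[Q]=\int F''(H_j)\big((D^2\G\otimes D^2\G)Q_x\big)\,dx,
\]
where both factors are evaluated at the same space-time point.

\begin{Lemma}\label{L5}
Let the data be measured at level $j\ge2$, and their images under $\RR$ at level $j+1$.

\textup{(i)} $\dn{\RR\rho}_p\le C_L\dn{\rho}_{p,c}$. For a source $\psi$, $\dn{\RR\psi-\A\tilde\psi}_p\le C_L|\gamma|\dn{\psi}_p$.

\textup{(ii)} If $\dn{Q}_{20}\le1$ and $X$ is the mass of $Q$, then
\[
\dn{L^n(\RR\otimes\RR)Q-X\,\ee\otimes\ee}_{20}\le C/L,\qquad\dn{\rho[Q]}_{p,c}\le C_L.
\]
\end{Lemma}

\begin{proof}
By \eqref{taylor} and Lemmas \ref{L2} and \ref{L3}, $\|a\|_{q,c}\le C_L$ for each fixed finite $q$, with $c$ depending on $q$. Both $F''(M)$ and $|M|^{-1}$ change by at most $C|M-M'|^{1/2}(|M|^{-3/2}+|M'|^{-3/2})$ when $M$ is replaced by $M'$. Interpolating with the moment of order $2.8$, we obtain
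\begin{equation}\label{sing}
\|F''(H_j)\|_{5/2,c}+\big\||H_j|^{-1}\big\|_{5/2,c}\le C_L.
\end{equation}

We first give the majorants. Let $\mu$ be a majorant of the datum. In (i), Lemma \ref{L1}(i) gives $C_L\int e^{-|y|}\mu(y)\,dy$, with an extra factor $|\gamma|$ in the second case. For the first element in (ii), \eqref{mass} gives $C\mu/L$. For $\rho[Q]$, Lemma \ref{L1}(i) and H\"older's inequality give
\[
C_L\,\big\||H_j|^{-1}\big\|_{L^{5/2}([1,8L^2]\times B_1)}\int e^{-|y|}\mu(y)\,dy.
\]
As $1/p=2/5+1/20$, this has $\|\cdot\|_{p,c}\le C_L$ by \eqref{sing}.

It remains to bound the effect of resampling in $L^1(\PP)$. We resample one factor at a time. The change of the datum is exponentially small in $L^2(\PP)$ by \eqref{interp}. The change of $F''(H_j)$ is controlled by \eqref{sing}. For the Green operator we use
\begin{equation}\label{res}
\G_a-\G_{a'}=\gamma\,\G_a\big((a-a'):D^2\G_{a'}\big),\qquad a'=a^{[r]}.
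\end{equation}
On $B_{r/2}$, $a-a'$ is exponentially small in every fixed $L^q$. Outside $B_{r/2}$, a slight change of the weight yields a factor $e^{-cr}$. So Lemma \ref{L1}(i) bounds \eqref{res} by $C_L|\gamma|e^{-cr}$, with a slightly smaller space-time exponent. For $\RR$, the Sobolev embedding restores the exponent. In $\rho[Q]$ the loss is harmless because $P$ is large. Finally, the rate $c$ becomes at least $1$ at the next level.
\end{proof}

The last argument also shows that resampling outside $B_r$ at level $j$ changes the operator $\RR:E\to E$ by at most $C_L|\gamma|e^{-cr}$ in expected operator norm.

\subsection*{Step 4. Contraction of first and second variations}

Fix a large $T$, and choose $J$ with $2\le T/L^{2J}\le2L^2$. Fix finitely many points $(t_i,x_i)\in[1,4]\times\R^n$, with $(t_0,x_0)=(1,0)$. Put $\Sigma(T)^2=\Var u(T,0)$ and
\[
[w]=\big(w(Tt_i,\sqrt Tx_i)/\Sigma(T)\big)_i,\qquad Y=[u-\E u].
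\]
A function at level $j$ is converted to the original units in the same way as $u_j$. Let $\Phi\in C^3$ have bounded second and third derivatives, and suppose that
\begin{equation}\label{tune}
\E\nabla\Phi(Y)=0,\qquad\E\,\nabla\Phi(Y)\cdot Y=0.
\end{equation}
Constants $C_\Phi$ may depend on $L$ and $\Phi$, but not on $T$, $\gamma$ or the positions of the points. For $2\le j\le J$ define
\begin{align*}
\cS_j(\psi)&=\E\,\nabla\Phi(Y)\cdot[\G\psi],\\
\cQ_j(Q)&=\int\E\,D^2\Phi(Y):\big([\G\,\cdot\,]\otimes[\G\,\cdot\,]\big)Q_x\,dx+\gamma\,\cS_j(\rho[Q]).
\end{align*}
These are first and second variations of $\E\Phi$. Inserting $\chi_+$ into each solution gives the exact identities
\begin{equation}\label{step}
\cS_j(\rho)=\cS_{j+1}(\RR\rho),\qquad\cQ_j(Q)=\cQ_{j+1}\big(L^n(\RR\otimes\RR)Q\big)+\gamma\,\cS_j\big((1-\chi_+^2)\rho[Q]\big),
\end{equation}
for $\rho$ supported in $1\le t\le2L^2$. By \eqref{tune}, $\cS_j$ vanishes on deterministic functions of $t$. Since $\G f_j-\chi(u_j-\E u_j)$ is such a function,
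\begin{equation}\label{zero}
\cS_j(f_j)=0.
\end{equation}
Let $b_j$ be the supremum of $|\cS_j(\psi)|+|\cQ_j(Q)|$ over homogeneous sources with $\dn{\psi}_p\le1$ and tensors with $\dn{Q}_{20}\le1$. They may depend on additional white noises. Lemmas \ref{L1}, \ref{L2} and \ref{L5} give $b_J\le C_\Phi$. By \eqref{step}, every $b_j$ is finite. Put
\[
\bar b_j=\sum_{\ell=1}^{J-j}4^{-\ell}b_{j+\ell}.
\]

The next lemma converts a first variation into a second variation.

\begin{Lemma}\label{L6}
Let $2\le j<J$. Let $\eta$ be a centered real field at level $j$, with $|\eta|\le2R$, that depends only on the noise in $B_R$. Then there is a real field $X$ with $\dn{X}_{20,c}\le C_R$ and $\E X=\langle\eta,\tilde f_j\rangle$ such that
\[
|\cS_{j+1}(\A\eta)-\cQ_{j+1}(X\,\ee\otimes\ee)|\le(C_RL^{-1}+C_L|\gamma|^{1/2})\,\bar b_j+C_\Phi4^{j-J}.
\]
\end{Lemma}

\begin{proof}
Let $\ee^*_y=\chi'(t-3)g_{t-3}(x-y)$ and $\psi^*=\int\eta(y)\ee_y^*\,dy$. As in Lemma \ref{L5}(i), $\cS_j(\psi^*)=\cS_{j+1}(\A\eta)+O(C_L|\gamma|b_{j+1})$.

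Let $u_j^y$ be obtained by using an independent copy of the noise in $B_R(y)$. Put
\[
a^y=F'(D^2u^y_j),\qquad\alpha_y=\G_{a^y}\ee_y^*,\qquad\beta_y=u_j^y-u_j.
\]
As $\eta(y)$ is centered and independent of $u_j^y$, we have $\E\,\eta(y)\nabla\Phi(Y+[\beta_y])\cdot[\alpha_y]=0$. Also $\alpha_y-\G\ee^*_y=\gamma\G((a^y-a):D^2\alpha_y)$. Therefore $\cS_j(\psi^*)=-D_0$, where
\begin{multline*}
D_\ell=\int\E\,\eta(y)\Big\{\big(\nabla\Phi(Y+[\beta_y])-\nabla\Phi(Y)\big)\cdot[\alpha_y]\\
+\gamma\nabla\Phi(Y)\cdot\big[\G\big(\chi_\ell^2(a^y-a):D^2\alpha_y\big)\big]\Big\}\,dy,
\end{multline*}
with $\chi_0=1$ and $\chi_\ell(t)=\chi(t/L^{2\ell})$ for $\ell\ge1$. By Lemma \ref{L5}(i) and its proof, $|D_0-D_1|\le C_L|\gamma|b_{j+1}$.

Let $\alpha^\ell$ and $\beta^\ell$ be the sources $\chi'\alpha_0$ and $\chi'\beta_0$, formed in the units of level $j+\ell$. Put $Q^\ell=L^{n\ell}\eta(0)\,\alpha^\ell\otimes\beta^\ell$ for $\ell\ge1$; the factor $L^{n\ell}$ comes from $dy$. By Lemma \ref{L2}, $\|\beta^0\|_{P,c}\le C_R$ in $E$. Both $\alpha_0$ and $\beta_0$ solve equations \eqref{lin}. So \eqref{mass} gives
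\begin{equation}\label{size}
|\alpha^\ell|_E\le\eps_\ell,\qquad\big\||\beta^\ell|_E\big\|_P\le C_R\eps_\ell,\qquad\eps_\ell=(CL^{-n/2})^\ell.
\end{equation}
Put $X=-\eta(0)\int\beta^0$. As in Lemma \ref{L5}(ii), $\dn{Q^1+X\ee\otimes\ee}_{20}\le C_R/L$. By independence, $\E X=\langle\eta,\tilde f_j\rangle$. It remains to estimate $\Delta_1$, where $\Delta_\ell=D_\ell-\cQ_{j+\ell}(Q^\ell)$.

Let $1\le\ell<J-j$. Use the units of level $j+\ell$ throughout, and write $H=H_{j+\ell}$. By \eqref{step},
\begin{equation}\label{tele}
\Delta_\ell-\Delta_{\ell+1}=\cQ_{j+\ell+1}(\hat Q^\ell)+\cS_{j+\ell}(\rho_\ell),
\end{equation}
where $\hat Q^\ell=Q^{\ell+1}-L^n(\RR\otimes\RR)Q^\ell$ and
\[
\rho_\ell=\gamma(1-\chi_+^2)L^{n\ell}\int\eta(y)\Big\{\chi^2(a^y-a):D^2\alpha_y-F''(H)\big(D^2\G\alpha^\ell_y,D^2\G\beta_y^\ell\big)\Big\}\,dy.
\]
Take $y=0$, and let $\bar a$ be the coefficient in the equation of $\beta_0$. Then
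\begin{equation}\label{diff}
\chi\alpha_0-\G\alpha^\ell=\gamma\G\big((a^0-a):\chi D^2\alpha_0\big),\qquad\chi\beta_0-\G\beta^\ell=\gamma\G\big((\bar a-a):\chi D^2\beta_0\big).
\end{equation}
By \eqref{taylor}, $|a^0-a|^P+|\bar a-a|^P\le C|D^2\beta_0|/|H|$. By \eqref{size} and Lemmas \ref{L1} and \ref{L3}, the expected integral of this over $[1,8L^2]\times\R^n$ is at most $C_L\eps_\ell$. Hence the functions \eqref{diff} have size $C_L|\gamma|\eps_\ell^{1+1/P}$ in $W^{2,1}_{P/2}$, with weight $e^{|x|/2}$ and moment $P/2$.

In $\rho_\ell$ we use this to replace $\G\alpha_y^\ell$ and $\G\beta_y^\ell$ by $\chi\alpha_y$ and $\chi\beta_y$. By \eqref{taylor}, what remains in the braces is at most $C|H|^{-1.1}|D^2\beta_y|^{1.1}|D^2\alpha_y|$. Note that $|H|^{-1.1}$ is bounded in $L^{5/2}$. H\"older's inequality gives
\[
\|\rho_\ell\|_{12/5}+\|\hat Q^\ell\|_{P/3}\le C_L|\gamma|L^{n\ell}\eps_\ell^{2+1/P}\le C_L|\gamma|L^{-c\ell}.
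\]
The last inequality holds for large $L$, since the constant in $\eps_\ell$ does not depend on $L$.

We also have the crude bound $\|\rho_\ell\|_{1,c}+\|\hat Q^\ell\|_{1,c}\le C_LL^{n\ell}$. Indeed, $\alpha^\ell$ and $\alpha^{\ell+1}$ are images of $\ee_0^*$ under products of the contractions $\RR_{a^0}$, to which the remark after Lemma \ref{L5} applies, because $a^0$ has the law of $a$. The sources $\beta^\ell,\beta^{\ell+1}$ are differences of two copies of the fields in Lemma \ref{L2}, and they decay faster than the weight of $E$ requires. The other factors were treated in Lemma \ref{L5}.

Since $12/5>p$ and $P/3>20$, we can apply \eqref{interp} with a small fixed $\vartheta$. It gives
\[
\|\rho_\ell\|_{p,c}+\|\hat Q^\ell\|_{20,c}\le C_L|\gamma|^{1/2}L^{-c\ell}\le C_L|\gamma|^{1/2}4^{-\ell}.
\]
By Lemma \ref{L5}(i), \eqref{tele} is at most $C_L|\gamma|^{1/2}4^{-\ell}b_{j+\ell+1}$ in absolute value. At $\ell=J-j$, the same size estimates and Taylor's formula for $\nabla\Phi$ give $|\Delta_{J-j}|\le C_\Phi4^{j-J}$. Summing over $\ell$ completes the proof.
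\end{proof}

\begin{Lemma}\label{L7}
For suitable $L$ and small $\gamma$, we have $b_j\le C_\Phi2^{j-J}$ for $2\le j\le J$.
\end{Lemma}

\begin{proof}
Let $j<J$ and $\Xi=\cQ_{j+1}(\ee\otimes\ee)$, so that $|\Xi|\le Cb_{j+1}$. We show that every variation at level $j$ is close to a multiple of $\Xi$.

The value $\cQ_{j+1}(Q)$ is unchanged if $Q$ is replaced by $Q_z$. Apply this to $X\ee\otimes\ee$, where $X$ is a real field at level $j$, and average over $|z|\le L^{-1/2}$. These translations change $\ee$ by $O(L^{-1/2})$ in $E$. So Lemma \ref{L4}(ii) gives
\begin{equation}\label{lln}
|\cQ_{j+1}(X\ee\otimes\ee)-\Xi\,\E X|\le CL^{-c}\dn{X}_{20,c}\,b_{j+1}.
\end{equation}

Let $\dn{Q}_{20}\le1$, and let $X$ be the mass of $Q$. By \eqref{step}, Lemma \ref{L5} and \eqref{lln},
\begin{equation}\label{Qest}
|\cQ_j(Q)-\Xi\,\E X|\le(CL^{-c}+C_L|\gamma|)\,b_{j+1}.
\end{equation}

Let $\dn{\psi}_p\le1$ and $\eta=(\tilde\psi)_R$. By \eqref{step} and Lemmas \ref{L5}(i) and \ref{L4}(i), $\cS_j(\psi)$ differs from $\cS_{j+1}(\A\eta)$ by at most $(\delta(R)+C_RL^{-c}+C_L|\gamma|)b_{j+1}$. Lemma \ref{L6} and \eqref{lln} then give
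\begin{equation}\label{Sest}
|\cS_j(\psi)-\Xi\,\langle\tilde\psi,\tilde f_j\rangle|\le\eps\,\bar b_j+C_\Phi4^{j-J},\qquad\eps=\delta(R)+C_RL^{-c}+C_L|\gamma|^{1/2}.
\end{equation}

Now apply \eqref{Sest} to $f_j$. We have $\dn{f_j}_p\le C$, $\langle\tilde f_j,\tilde f_j\rangle=1$, and $\cS_j(f_j)=0$ by \eqref{zero}. Hence $|\Xi|\le C\eps\bar b_j+C_\Phi4^{j-J}$. The coefficients of $\Xi$ in \eqref{Qest} and \eqref{Sest} are at most $C$, so
\[
b_j\le C\eps\,\bar b_j+C_\Phi4^{j-J}.
\]
Choose $R$, then $L$, then $\gamma_0$, so that $C\eps\le1/2$. These choices do not depend on $\Phi$ or $T$. The lemma follows by downward induction on $j$.
\end{proof}

\bigskip
\noindent\textbf{Proof of Theorem \ref{T1}.}
Let $\Phi$ be any $C^3$ function with bounded second and third derivatives. Let $Y^\theta$ be the vector $Y$ for the path \eqref{path}. The difference quotients of $u^\theta$ in $\theta$ solve \eqref{lin} for $t>4L^2$. Their coefficients converge almost everywhere to $F'(D^2u)$, by Lemma \ref{L3}. So $w=\partial_\theta u^\theta$ exists, and $\E\Phi(Y^\theta)$ is differentiable.

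Put $\hat w=u^2\cos\theta-u^1\sin\theta$. Then $w-\hat w$ vanishes at $t=4L^2$, and afterwards solves \eqref{lin} with $a=F'(D^2u)$ and
\[
f=\gamma\{a:D^2\hat w-F(D^2u^2)\cos\theta+F(D^2u^1)\sin\theta\}.
\]
The proof of Lemma \ref{L5}(i) shows that the source $\chi'w$ at level 2 has $\dn{\chi'w}_p\le C_L$.

For all $\theta$ we have $\E Y^\theta=0$ and $\E(Y_0^\theta)^2=1$. Subtracting from $\Phi$ a linear function and a multiple of the square of the zeroth coordinate therefore does not change $\frac d{d\theta}\E\Phi(Y^\theta)$. At any given $\theta$ we can achieve \eqref{tune} in this way, with coefficients at most $C_\Phi$. By \eqref{tune}, the derivatives of the centering and of $\Sigma(T)$ contribute nothing. So the derivative equals $\cS_2(\chi'w)$. Lemma \ref{L7} gives, with $\kappa=\log2/(2\log L)$,
\begin{equation}\label{main}
|\E\Phi(Y^0)-\E\Phi(Y^{\pi/2})|\le C_\Phi T^{-\kappa}.
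\end{equation}

Now let $u$ solve \eqref{eq}. Take $u^1=u$, and let $u^2$ be an independent copy of $u(bt,\sqrt bx)$, where $1\le b\le4$. These data satisfy Condition B with a common constant, for which we choose $L$ and $\gamma_0$. The vector $Y$ of $u^2$ at time $T$ has the law of that of $u$ at time $bT$. Summing \eqref{main} along a geometric sequence, we see that $\E\Phi(Y)$ converges as $T\to\infty$, with error $O(T^{-\kappa})$. By \eqref{main} again, the limit is the same as for one fixed Gaussian datum.

Taking $\Phi$ quadratic, we obtain $\Sigma(bT)/\Sigma(T)=\varphi(b)+O(T^{-\kappa})$ uniformly in $b\in[1,4]$. The function $\varphi$ is positive, continuous and multiplicative, so $\varphi(b)=b^{-\nu}$ for some $\nu$. Summing the errors gives $T^\nu\Sigma(T)=A(1+O(T^{-\kappa}))$ with $A>0$.

By Lemma \ref{L2}, $|\nu-n/4|\le C_L|\gamma|$, and $\partial_t\E u=\gamma\E F(D^2u)=O(t^{-\nu-1})$. Hence $\E u(t,x)=\bar u+O(t^{-\nu})$ for some $\bar u$. The same lemma shows that the fields $U_T=A^{-1}T^\nu\{u(Tt,\sqrt Tx)-\bar u\}$ are tight, together with their first two spatial derivatives and their time derivative. Every limit point $U$ is a homogeneous classical solution of polynomial growth, whose covariance decays exponentially.

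We have identified the law of $U(1,\cdot)-\E U(1,0)$. Changing $T$ identifies that of $U(t,\cdot)-\E U(t,0)$ for every $t$. The mean is $\E U(t,0)=-\gamma\int_t^\infty\E F(D^2U)\,d\tau$. The values at time $t$ determine the later values by uniqueness. So the limit point is unique and does not depend on the datum. Self-similarity follows from $U_{bT}(t,x)=b^\nu U_T(bt,\sqrt bx)$. This proves (i) and (ii).

Finally, suppose that $U$ is Gaussian. Then $M=D^2U(1,0)$ and $\gamma F(M)=(\partial_t-\Delta)U(1,0)$ are jointly Gaussian. A component of a Gaussian vector that is a function of the other components is an affine function of them. The spectral density of $U(1,\cdot)$ is continuous and not identically zero, so $M$ is nondegenerate in the space of symmetric matrices. Thus $\gamma F$ is affine everywhere, hence linear. \qed

\bigskip
\noindent\textbf{Proof of Theorem \ref{T2}.}
We first study $c_F$. The kernel $\mathcal C(t,t')=\langle F(D^2V(t)),F(D^2V(t'))\rangle$ is symmetric and homogeneous of degree $-2$. The first chaos contributes nothing, because $s(D^2V(t))=0$. The correlations between $D^2V(1,0)$ and $D^2V(t,x)$ have squared $L^2(dx)$ norm $O(t^{-2})$. So the higher chaoses give $\mathcal C(1,t)=O(t^{-n/4-3})$ as $t\to\infty$. Hence $c_F$ is finite, and
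\begin{equation}\label{log}
s\Big(\int_1^TF(D^2V(t))\,dt\Big)^2=(c_F+o(1))\log T.
\end{equation}
In the spectral representation, each chaos contributes to $\mathcal C(1,t)$ the integral of a square against a positive Gaussian weight. The second chaos contributes a positive multiple of
\[
\int\mathcal B(\xi\otimes\xi,\xi\otimes\xi)^2e^{-2(1+t)|\xi|^2}d\xi,\qquad\mathcal B=\E F''(D^2V(1,0)).
\]
If $F$ is convex and not linear, the form $\mathcal B$ is nonnegative and nonzero. The matrices $\xi\otimes\xi$ span the symmetric matrices, so this integral is positive. Thus $c_F>0$.

By universality we may take $u_0=\zeta=k*W$ with $\int k=1$. Put $I(T)=s(u(T))^2$. The correlation between $u(T,0)$ and $u(T,\sqrt Tx)$ converges with error $O(T^{-\kappa})$, uniformly in $x$. By Lemma \ref{L2}, it decays exponentially in $x$ and its integral is bounded below. Hence, uniformly in small $\gamma$,
\begin{equation}\label{I}
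\log I(T^2)-\log I(T)=(n/2-2\nu)\log T+O(T^{-\kappa/2}).
\end{equation}

Adding a constant to $\zeta$ adds the same constant to $u$. Gaussian integration by parts, with cutoffs tending to the constant function and Lemma \ref{L1}(i), therefore gives $\langle\zeta,u(T)\rangle=1=s(\zeta)^2$. By Duhamel's formula,
\begin{equation}\label{exact}
I(T)=1+\gamma^2s\Big(\int_0^TF(D^2u(t))\,dt\Big)^2.
\end{equation}

Let $T=|\gamma|^{-6/\kappa}$. Only levels $j\le C_L\log(1/|\gamma|)$ occur up to time $T^2$, and for these $\sigma_j$ is comparable to $L^{-nj/2}$. Apply Duhamel's formula to $D^2(u-g_t*\zeta)$ at level $j$. Each level up to $j$ contributes at most $C_L|\gamma|$ in $L^2$, by \eqref{ros} and Lemma \ref{L2}; for the last two levels we use Lemma \ref{L1}(i). Thus, in the units of level $j$,
\[
\|D^2u-D^2V\|_2\le C_L\big(|\gamma|(j+1)+L^{-j}\big).
\]
Both Hessians have $\|\cdot\|_{2,c}\le C_L$, and $s(X)^2\le C\|X\|_2\|X\|_{2,c}$ for every real field $X$. Summing over the levels, we see that the seminorms $s(\cdot)$ in \eqref{exact} and \eqref{log} differ by $O(1)$, at both times $T$ and $T^2$. So the left side of \eqref{I} equals $\gamma^2(c_F+o(1))\log T$. Since $T^{-\kappa/2}=|\gamma|^3$, the theorem follows. \qed

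\bigskip
\noindent\textbf{Proof of Theorem \ref{T3}.}
Let $\phi\in C_c^\infty(\R^n;\R^d)$ and $G_T=T^{-n/4}\sum_i\int\phi_i(x/\sqrt T)\,W_i(dx)$. Shift each $W_i$ by $T^{-n/4}\phi_i(x/\sqrt T)$. With probability tending to one, this changes $u_0$ by at most $CT^{-n/4}(\log T)^K$, uniformly in $x$. By comparison, the same bound holds for the change of $u$. Since $\nu<n/4$, the change of $U_T$ tends to zero. By the Cameron--Martin formula,
\[
\E\big[e^{G_T-\|\phi\|_{L^2}^2/2}\,\Psi(U_T)\big]-\E\Psi(U_T)\to0
\]
for every bounded uniformly continuous $\Psi$. Hence, in every joint limit, the noise has the Laplace functional of white noise conditionally on $U$. \qed

\bigskip
\noindent\textbf{Appendix: Proof of Lemma \ref{L1}.}

(i) Let first $\gamma=0$. Cut $f$ into pieces supported over unit cubes of $\R^n$. Over neighboring cubes the weight is comparable to a constant, and we use the parabolic Calder\'on--Zygmund estimate \cite[Chapter VII]{Li}. At distance $r\ge1$, the heat kernel and its derivatives are at most $C_Te^{-cr^2/T}$, while the weight changes by a factor at most $Ce^{4r}$. Young's inequality for sums gives the estimate for $\G_0$. For small $\gamma$, the equation $w=\G_0f+\gamma\G_0(a:D^2w)$ is then solved by a Neumann series.

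(ii) The difference quotients of $u$ in $x$ solve \eqref{lin} with $f=0$. Part (i) and the usual cutoff and interpolation argument bound their interior $W_P^{2,1}$ norms by their $L^P$ norms. The H\"older bound follows from the Sobolev embedding, as $P>2(n+2)$.

(iii) This is a Campanato iteration. Let $M(r)$ be the mean of $D^2w$ on $Z_r$, and let $O(r)$ be the root mean square of $D^2w-M(r)$ there. On $Z_r$, the function $w-\gamma\G_0(1_{Z_r}a:D^2w)$ is caloric, and so is its Hessian. Interior estimates for the heat equation and the $L^2$ bound for $D^2\G_0$ give, for $0<\vartheta<1/2$,
\[
O(\vartheta r)\le C\vartheta O(r)+C_\vartheta|\gamma|\big(|M(r)|+O(r)\big),\qquad|M(\vartheta r)-M(r)|\le C_\vartheta O(r).
\]
Fix $\vartheta$ with $C\vartheta\le1/4$. Then fix $\eps'>0$ with $1-C_\vartheta\eps'\ge\max(1/2,\vartheta^{1/1000})$. For small $\gamma$, the inequality $O(r)\le\eps'|M(r)|$ passes from $r$ to $\vartheta r$, and it implies $|M(\vartheta r)|\ge\vartheta^{1/1000}|M(r)|$.

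The functions $\Gamma_k$ are smooth near $(1,0)$, and the matrices $\Gamma_k(1,0)=g_1(y_k)(y_k\otimes y_k/4-I/2)$ are linearly independent. So we can choose $r_0$, and then $\eps_0$, such that $O(r_0)\le\eps'|M(r_0)|$ and $|M(r_0)|\ge c|\xi|$. Iteration from $r_0$ proves the assertion. \qed

\end{document}
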